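\documentclass[a4paper,12pt]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[marg=3cm]{geometry}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\e{{\epsilon}}
\def\g{{\gamma}}
\def\s{{\sigma}}
\def\o{{\omega}}
\def\D{{\mathcal D}}
\def\U{{\mathcal U}}
\def\Orb{{\mathcal O}}
\def\meas{{\rm meas}\,}
\def\ls{\lesssim}
\def\nl{\vglue0.2truecm\noindent}
\def\fine{\hfill$\blacksquare$}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{{\bf 1}_{\{#1\}}}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{oss}{Remark}

\begin{document}

\title{Secular stability of the planetary many--body\\ problem with crossing orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The classical stability theorems for the planetary many--body problem need the Keplerian ellipses of the planets to stay apart. We consider any number of planets of mass $O(\e)$ in space, with arbitrary eccentricities and inclinations, and we let their ellipses cross. For most initial data we prove that the semi--major axes remain almost constant for times of order $\e^{-4/3}$ (up to a logarithmic factor), that the ellipses obey Gauss's secular equations through their crossings, and that the first crossing predicts the first close encounter.
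\end{abstract}

\tableofcontents

\section{Introduction}

A planetary system is formed by a Sun of mass $1$ and by $n\ge2$ planets of masses $\e m_1,\dots,\e m_n$, moving in $\R^3$ under their mutual attraction. The numbers $m_j>0$ are fixed and $\e$ is small. Let $q_0,\dots,q_n$ be the positions with respect to the center of mass, and put $c_j:=\sqrt{1+\e m_j}$, $x_j:=q_j-q_0$, $v_j:=c_j\dot q_j$. Newton's equations take the form
\begin{equation}\label{Newton}
\dot x_j=c_jv_j+\e w_j\ ,\qquad \dot v_j=-c_j\frac{x_j}{|x_j|^3}+\e F_j\ ,\qquad j=1,\dots,n\ ,
\end{equation}
where
$$
w_j:=\sum_{i\ne j}\frac{m_i}{c_i}\,v_i\ ,\qquad F_j:=c_j\sum_{i\neq j}m_i\frac{x_i-x_j}{|x_i-x_j|^3}\ .
$$
Their flow preserves the Lebesgue measure of $\R^{6n}$, denoted by ``meas''. The osculating ellipse of the $j^{\rm th}$ planet is described by $z_j=(a_j,G_j,e_j)$, that is, by its semi--major axis, angular momentum and eccentricity vector:
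$$
-\frac1{2a_j}=E_j:=\frac{|v_j|^2}2-\frac1{|x_j|}\ ,\qquad G_j:=x_j\times v_j\ ,\qquad e_j:=v_j\times G_j-\frac{x_j}{|x_j|}\ .
$$

\nl
The classical theory of planetary perturbations rests on two assertions.

\nl
{\bf Laplace--Lagrange statement:} {\sl The semi--major axes undergo no secular variation.}

\nl
{\bf Gauss's statement:} {\sl In the slow time $\s=\e t$, the ellipses evolve as if the mass of each planet were spread along its own ellipse.} In formulae, with $z=(z_1,\dots,z_n)$ and with $\av{\cdot}$ denoting the average over the mean anomalies,
\begin{equation}\label{Gauss}
\frac{dz_j}{d\s}=b_j(z):=\sum_{i\ne j}m_i\Big\langle \partial_{v_j}z_j\cdot\frac{x_i-x_j}{|x_i-x_j|^3}\Big\rangle\ .
\end{equation}

\nl
Near circular and coplanar motions, KAM theory gives the first statement its strongest possible form.

\begin{teo}[\bf Arnold \cite{A}, Herman, F\'ejoz \cite{F}; Chierchia, Pusateri \cite{CPu}]\label{AHF}
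For small $\e$, a set of positive measure of initial data, close to circular and coplanar Keplerian motions with distinct radii, evolves on real--analytic Lagrangian invariant tori of {\rm(\ref{Newton})}.
\end{teo}

\noindent
Measure estimates and the full Kolmogorov non--degeneracy were obtained in \cite{CPi}. Finite eccentricities and inclinations were reached in \cite{P} for widely spaced planets, and arbitrary masses are treated in \cite{arb}. Nekhoroshev's theory \cite{Nek,Nie} bounds the variation of the semi--major axes of all solutions over exponentially long times, as long as the ellipses remain uniformly apart. Over longer times the semi--major axes can drift \cite{CFG}.

\nl
The perturbative theory behind these results uses the smoothness of the interaction on the unperturbed tori, which fails when two ellipses meet. In space this is a condition of codimension one, and the secular evolution does not avoid it. At a crossing the vector field $b$ is discontinuous, and the planets have very close encounters. What is rigorously known in this region concerns mainly special solutions, such as second species orbits \cite{BM} and collision orbits \cite{GKZ}. A generalized solution of the averaged restricted problem, passing through the crossings, was introduced by Gronchi and Milani \cite{GM} and compared numerically with the true motion (see also \cite{GT}). We know of no theorem relating it to Newton's equations.

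\nl
In this paper we prove both classical statements, for most initial data, in the whole elliptic region. Fix $0<A_-<A_+$ and set
$$
\D:=\{(x,v)\in\R^{6n}:\ A_-\le a_j\le A_+\,,\ \forall\, j\}\ ,\qquad \eta_\e:=\e^{1/3}|\log\e|^3\ .
$$
The set $\D$ has finite measure. Nothing is assumed on the eccentricities, the inclinations, the order of the planets or their resonances.

\begin{teo}\label{thm.LL}
There exists $C>0$ such that the following holds for all small $\e$, all $T\ge0$ and all $0<\delta\le1$. For the initial data in $\D$ outside a set of measure at most
$$
C\,\delta^{-1}\,(1+\e T)\,\eta_\e\ ,
$$
the solution of {\rm(\ref{Newton})} exists for $|t|\le T$ and satisfies
$$
|a_j(t)-a_j(0)|\le\delta\ ,\qquad \forall\ |t|\le T\,,\ \forall\ j\ .
$$
\end{teo}

\noindent
Thus, with probability tending to one, there is no collision, no ejection and no appreciable change of the semi--major axes during any time $T=o(\e^{-4/3}|\log\e|^{-3})$. This is longer than the secular time $1/\e$ by almost a factor $\e^{-1/3}$.

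\nl
To state the second result, call {\sl regular} a continuous, piecewise smooth solution of (\ref{Gauss}) which meets the crossing hypersurface only transversally (Definition~\ref{def.reg} below).

\begin{teo}\label{thm.G}
{\rm (i)} Through almost every $z$ there passes a unique regular solution $\Phi^\s(z)$ of {\rm(\ref{Gauss})}, defined for all $\s\in\R$. Let $\s_*\in[0,\infty]$ be the first time $\s\ge0$ at which two of its ellipses meet. Then $\s_*<\infty$ on a subset of $\D$ of positive measure.

\nl
{\rm (ii)} For every $S,\vartheta>0$ there exists $C>0$ such that, for all small $\e$ and for the initial data in $\D$ outside a set of measure at most $\vartheta$,
$$
\big|z(t)-\Phi^{\e t}(z(0))\big|\le C\,\eta_\e\ ,\qquad \forall\ 0\le t\le S/\e\ .
$$
\end{teo}

\noindent
These theorems do not hold because the planets manage to avoid each other. Indeed, let $T_R$ be the first time $t\ge0$ at which two planets are at distance at most $R$ (or at which the solution ceases to exist, if this happens earlier).

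\begin{teo}\label{thm.enc}
Let $R=R(\e)\to0$ with $R/\eta_\e\to\infty$. Then, for every $S>0$,
$$
\min\{\e T_R,S\}\longrightarrow\min\{\s_*,S\}\qquad\mbox{in measure on $\D$, as $\e\to0$}\ .
$$
In particular,
\begin{equation}\label{upper}
\limsup_{\e\to0}\ \meas\{T_R=\infty\}\ \le\ \meas\{\s_*=\infty\}\ <\ \meas\D\ .
\end{equation}
\end{teo}

\begin{oss}\rm
{\small Some comments on the statements and on the proofs follow.
\begin{itemize}
\item[(i)] In \cite[Remark 1, (v)]{CPu} it is asked how the measure of the invariant tori behaves as $\e\to0$. Estimate (\ref{upper}) is a global upper bound: motions in which the planets stay apart for ever, such as those of Theorem~\ref{AHF}, are asymptotically confined to the set where Gauss's flow never produces a crossing. Theorem~\ref{thm.enc} also justifies, for planets of radius $R$, the use of orbit crossing as a criterion for collision, as in \cite{O,LP}.

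\item[(ii)] The scale $\e^{1/3}$ is that of Hill's radius. Heuristically, encounters at distance $\Delta$ occur at a rate $\Delta^2$ and change the energies by $\e/\Delta$. The time span of Theorem~\ref{thm.LL} therefore includes encounters at distances of about $\e^{2/3}$, deep inside Hill's sphere. Encounters at distances of order $\e$ change the semi--major axes by an amount of order one, so an exceptional set cannot be avoided.

\item[(iii)] All three theorems are deduced from one averaging theorem (Theorem~\ref{thm.av}), proved in \S~\ref{sec.av}. The idea of estimating the averaging error in the mean over the initial data, by means of an invariant measure, goes back to Anosov, Kasuga and Neishtadt \cite{An,K,Nei}; see \cite[Ch.~6]{AKN}. Their theorems concern smooth perturbations, whereas here the force is not even square integrable. The new ingredients are a decomposition of the interaction according to the duration of the encounters, a two--point estimate which is uniform with respect to tangent and nearly radial ellipses (Lemma~\ref{lem.mean}), and a sharing of the Sun's recoil energy among the planets (\S~\ref{sec.LL}).

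\item[(iv)] We list some questions which we do not settle.
\begin{itemize}
\item We do not claim that the exponent $4/3$ is optimal. The heuristics in (ii) suggests that the semi--major axes of crossing planets change appreciably only after a time $\e^{-2}/|\log\e|$.
\item In the plane the force is not integrable. Our proof does not apply there, and we expect both classical statements to fail for crossing ellipses.
\item Find the law of $\e T_R$ when $R$ is a fixed multiple of $\e^{1/3}$.
\end{itemize}
\end{itemize}}
\end{oss}

\section{Averaging of singular observables}\label{sec.av}

In this section we recall some facts on Keplerian motion (\S~\ref{sub.kep}), state the averaging theorem (\S~\ref{sub.stat}) and prove it (\S~\ref{sub.proof}).

\subsection{Keplerian motions}\label{sub.kep}

We use the following notation.
\begin{itemize}{\footnotesize
\item $f\ls g$ means $f\le Cg$ with $C$ depending only on $n$, the $m_j$ and $A_\pm$; $f\asymp g$ means $f\ls g\ls f$. We always assume $\e$ small, and we put $l(u):=1+|\log u|$.
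\item $r_j:=|x_j|$ and $\D':=\{A_-/2\le a_j\le 2A_+\,,\ \forall j\}$. On $\D'$ one has $r_j\ls1$, $|G_j|\ls 1$ and $|v_j|^2\le 2/r_j$.
\item The vector field of (\ref{Newton}) is $K+\e X$, where
$$
K:=\sum_jc_jK_j\ ,\qquad K_j:=v_j\cdot\partial_{x_j}-\frac{x_j}{r_j^3}\cdot\partial_{v_j}\ ,\qquad X:=\sum_j\big(w_j\cdot\partial_{x_j}+F_j\cdot\partial_{v_j}\big)\ .
$$
\item $\zeta:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.
}\end{itemize}

\nl
Consider one planet, and drop the index. The Keplerian orbit through $(x,v)$, parametrized by the increment $s$ of the eccentric anomaly, is given by Lagrange's formulae \cite[\S~4.3]{B}:
\begin{equation}\label{Lagr}
\begin{split}
x(s)&=x+\sqrt a\,r\,v\,\sin s+a\Big((x\cdot v)v-\frac xr\Big)(1-\cos s)\ ,\qquad v(s)=\frac{x'(s)}{\sqrt a\,r(s)}\ ,\\
r(s)&=|x(s)|=a+(r-a)\cos s+\sqrt a\,(x\cdot v)\sin s\ .
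\end{split}
\end{equation}
The increment of the mean anomaly is $\theta(s)=a^{-1}\int_0^sr(s')\,ds'$, and the elapsed time is $a^{3/2}\theta(s)$. We write $\phi^{\theta(s)}(x,v):=(x(s),v(s))$; thus $\phi^\theta$ is $2\pi$--periodic in $\theta$. Observe that $x(s)$, $r(s)$ and $\theta(s)$ are smooth functions of $s$ and of
\begin{equation}\label{P}
P:=\Big(a,\ r,\ x\cdot v,\ x,\ rv,\ (x\cdot v)v-\frac xr\Big)\ ,
\end{equation}
and that $P$ is bounded on $\D'$, even for radial orbits.

\nl
Lebesgue measure decomposes as $dx\,dv=da\,d\nu_a$, with $d\nu_a:=(2a^2)^{-1}|v|\,dx\,d\hat v$. Here $|x|<2a$, $|v|=(2/r-1/a)^{1/2}$, and $\hat v\in S^2$ is the direction of $v$. The measure $\nu_a$ is invariant under $\phi^\theta$ and under the rotations of $v$ about the axis $\R x$. Since $|G|=r|v|\sin\angle(x,v)$ and $1/\sin$ is integrable on the sphere, we have, uniformly in $a\in[A_-/2,2A_+]$,
\begin{equation}\label{marg}
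\begin{array}{l}
\mbox{the $x$--marginal of $\nu_a$ has density $\ls r^{-1/2}$\ ,}\\[1mm]
\mbox{the $x$--marginal of $|G|^{-1}\nu_a$ has density $\ls r^{-1}$\ .}
\end{array}
\end{equation}
In particular,
\begin{equation}\label{third}
\int r^{-2}\,d\nu_a\ls1\ ,\qquad\quad \sup_{y\in\R^3}\int|x-y|^{-2}\,d\nu_a\ls1\ .
\end{equation}

\subsection{An averaging theorem}\label{sub.stat}

Fix any two planets and label them $1$ and $2$. For $\theta\in\T^2$ let $\phi^\theta:=(\phi^{\theta_1},\phi^{\theta_2})$ act on the pair, so that $\av f$ is the mean of $f\circ\phi^\theta$ over $\T^2$. Put
$$
\Delta:=|x_1-x_2|\ ,\qquad r:=\min\{r_1,r_2\}\ ,\qquad \ell:=\min\{r,\Delta\}\ ,\qquad W:=r^{-1/2}\Delta^{-2}\ .
$$
The weight $W$ bounds the power of the mutual attraction. The time in which the configuration changes appreciably is measured by the smooth function
$$
\tau:=\big(r_1^{-1/2}+r_2^{-1/2}\big)^{-1}\big(r_1^{-1}+r_2^{-1}+\Delta^{-1}\big)^{-1}\asymp r^{1/2}\ell\ .
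$$
Note that $|\partial_x^\alpha\tau|\ls\tau\ell^{-|\alpha|}$ for $|\alpha|\le5$, where $x=(x_1,x_2)$, and that $\tau\ls\ell$ on $\D'$.

\begin{defin}\label{def.adm}
A function $g(x_1,v_1,x_2,v_2)$, smooth on the elliptic states with $r\Delta\neq0$, is {\bf admissible} if there is a constant $M$ such that, on $\D'$,
\begin{equation}\label{symb}
\big|\partial_x^\alpha\partial_{v_1}^{\beta_1}\partial_{v_2}^{\beta_2}g\big|\le M\,W\,\ell^{-|\alpha|}\,r_1^{|\beta_1|/2}\,r_2^{|\beta_2|/2}\qquad{\rm for}\quad |\alpha|+|\beta_1|+|\beta_2|\le5\ .
\end{equation}
The least such $M$ is denoted by $\|g\|$.
\end{defin}

\noindent
Let $\xi(t)$ be the solution of (\ref{Newton}) with initial datum $\xi\in\D$. Let $T_*=T_*(\xi)$ be the first time $t\ge0$ at which it does not belong to
$$
\U:=\big\{A_-/2<a_j<2A_+\,,\quad |x_i-x_j|>\e\,,\quad r_ir_j>\e^{4/3}\,,\quad\forall\, j\,,\ \forall\, i\ne j\big\}\ .
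$$
The closure of $\U$ is compact and free of collisions, so the solution exists up to time $T_*$. Write $T':=\min\{T,T_*\}$. By Liouville's theorem, for every measurable $f\ge0$,
\begin{equation}\label{Liouville}
\int_\D\int_0^{T'}f(\xi(t))\,dt\,d\xi\le T\int_\U f\,d\xi\ .
\end{equation}

\begin{teo}\label{thm.av}
For every admissible $g$ and every $T\ge0$,
$$
\int_\D\ \sup_{0\le t\le T'}\Big|\,\e\int_0^t\big(g-\av g\big)(\xi(t'))\,dt'\Big|\ d\xi\ \ls\ \|g\|\,(1+\e T)\,\eta_\e\ .
$$
\end{teo}

\subsection{Proof of Theorem \ref{thm.av}}\label{sub.proof}

We shall solve, approximately, the homological equation for the part of $g$ where $\tau\ge\e^{1/3}$, and neglect the rest. This requires two preparations: estimates on the mean values of the interaction, and estimates on its Fourier coefficients.

\subsubsection{Step 1: Mean values of the interaction}

For $u,\mu>0$ let
$$
W_u:=W\,\ind{\tau\le u}\ ,\qquad B_\mu:=r_1^{-2}r_2^{-1/2}+r_2^{-2}r_1^{-1/2}+\frac{r^{-1/2}}{\Delta^2+\mu^2}\ .
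$$

\begin{lem}\label{lem.mean}
Let $a_1,a_2\in[A_-/2,2A_+]$ and $\nu:=\nu_{a_1}\otimes\nu_{a_2}$. For $0<u,\mu\ls1$,
\begin{equation}\label{mean}
\int W_u\,d\nu\ls u\,l(u)\ ,\qquad\quad \int\av{W_u}\,B_\mu\,d\nu\ls u\,l(u)\,l(\mu)^2\ .
\end{equation}
\end{lem}

\noindent
The second estimate says that, on average, ellipses which almost cross are perturbed more than typical ones only by a logarithmic factor.

\nl
{\bf Proof of Lemma~\ref{lem.mean}.} We first show that
\begin{equation}\label{J}
J:=\int\frac{W_u}{|G_1|\,|G_2|}\,d\nu\ls u\,l(u)\ ,
\end{equation}
which contains the first estimate. By (\ref{marg}), $J\ls\iint W_u\,(r_1r_2)^{-1}dx_1dx_2$, the integral being over a bounded set. By symmetry we may restrict it to $r=r_1\le r_2$, where $r_2\ge\max\{r,\Delta/2\}$. Using polar coordinates for $x_1$ and for $x_2-x_1$, we get
$$
J\ls\iint\frac{r^{1/2}}{\max\{r,\Delta\}}\,\ind{r^{1/2}\min\{r,\Delta\}\ls u}\,dr\,d\Delta\ .
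$$
The region $\Delta\ge r$ contributes $\ls\int_0^{Cu^{2/3}}r^{1/2}\,l(r)\,dr\ls u\,l(u)$. The region $\Delta\le r$ contributes $\ls\int_0^Cr^{-1/2}\min\{r,ur^{-1/2}\}\,dr\ls u\,l(u)$. This proves (\ref{J}).

\nl
Since $\nu$ is $\phi^\theta$--invariant, $\int\av{W_u}B_\mu\,d\nu=\int W_u\av{B_\mu}\,d\nu$. Now rotate $v_2$ by an angle $\alpha$ about the axis $\R x_2$. This preserves $\nu$, $W_u$, $|G_1|$ and $|G_2|$; it leaves the first ellipse fixed and rotates the second one rigidly. In view of (\ref{J}), it is enough to prove that
\begin{equation}\label{rot}
\frac1{2\pi}\int_0^{2\pi}\av{B_\mu}\,d\alpha\ls\frac{l(\mu)^2}{|G_1|\,|G_2|}\ .
\end{equation}
If $\varphi$ is the polar angle along the $j^{\rm th}$ ellipse, then $dt=r_j^2\,d\varphi/|G_j|$, so that $\av{r_j^{-2}}\ls1/|G_j|$. This settles the first two terms of $B_\mu$, which are $\ls r_1^{-2}r_2^{-2}$.

\nl
For the last term use $r^{-1/2}\ls r_1^{-1/2}r_2^{-1/2}$. Let $y$ be a point of the first ellipse, at distance $\varrho$ from the axis. Let $y'$ be a point of the second one and $y'_\alpha$ its rotation by $\alpha$. Let $h$ be the distance of $y'$ from the circle obtained by rotating $y$ about the axis. The identity $\frac1{2\pi}\int_0^{2\pi}(A-B\cos\alpha)^{-1}d\alpha=(A-B)^{-1/2}(A+B)^{-1/2}$ gives
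$$
\frac1{2\pi}\int_0^{2\pi}\frac{d\alpha}{|y-y'_\alpha|^2+\mu^2}\le\frac1{\sqrt{h^2+\mu^2}\,\sqrt{\varrho^2+\mu^2}}\ .
$$
The plane of the second ellipse contains the axis, so $h$ is the distance of $y'$ from the set of (at most two) points where the circle meets this plane. An ellipse has length $\ls u'$ inside any disc of radius $u'$. Moreover, in terms of the arc length $\varsigma$, we have $dt=d\varsigma/|v_2|\le r_2\,d\varsigma/|G_2|$. Hence, for every $y$,
$$
\oint\frac{r_2^{-1/2}\,dt}{\sqrt{h^2+\mu^2}}\ls\frac1{|G_2|}\oint\frac{d\varsigma}{\sqrt{h^2+\mu^2}}\ls\frac{l(\mu)}{|G_2|}\ .
$$
On the first ellipse, measure $\varphi$ from the projection of the axis on its plane (from any direction, if the projection is a point). Then $\varrho\ge r_1|\sin\varphi|$, and
$$
\oint\frac{r_1^{-1/2}\,dt}{\sqrt{\varrho^2+\mu^2}}\ls\frac1{|G_1|}\int_0^{2\pi}\frac{d\varphi}{\sqrt{\sin^2\varphi+\mu^2}}\ls\frac{l(\mu)}{|G_1|}\ .
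$$
The periods are $\asymp1$, and (\ref{rot}) follows. \fine

\subsubsection{Step 2: Fourier coefficients}

For $k\in\Z^2$ define the function on phase space
$$
f_k:=\frac1{(2\pi)^2}\int_{\T^2}(f\circ\phi^\theta)\,e^{-ik\cdot\theta}\,d\theta\ .
$$
Thus $f_0=\av f$, $|f_k|$ depends only on $(z_1,z_2)$, and
\begin{equation}\label{eig}
K_jf_k=(K_jf)_k=ik_ja_j^{-3/2}f_k\ ,\qquad Kf_k=i(k\cdot\o)f_k\ ,\qquad \o_j:=c_ja_j^{-3/2}\ .
\end{equation}
The size of the perturbation acting on the pair is measured by
$$
\beta:=\sum_{j=1,2}\big(r_j^{-2}|w_j|+r_j^{-1/2}|F_j|\big)\ .
$$

\begin{lem}\label{lem.Four}
Let $f$ be admissible, with $\|f\|\ls1$ and with support in $\{u/4\le\tau\le u\}$. Put $M_u:=\av{W\ind{u/4\le\tau\le u}}$. Then the $f_k$ are smooth and, on $\D'$,
$$
|f_k|\ls\frac{M_u}{(1+u|k|)^{4}}\ ,\qquad\quad |Xf_k|\ls\frac{\beta}{u}\,\frac{M_u}{(1+u|k|)^{3}}\ .
$$
Moreover $M_u\le\av{W_u}$ and $M_u\ls u^{-2}$.
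\end{lem}

\nl
{\bf Proof of Lemma~\ref{lem.Four}.} The last assertion follows from $W\ls\tau^{-2}$, and it is clear that $|f_k|\ls M_u$. To differentiate $f_k$, pass to the eccentric anomalies:
$$
f_k=\frac1{(2\pi)^2}\int_{\T^2}f\big(x_1(s_1),v_1(s_1),x_2(s_2),v_2(s_2)\big)\prod_{j=1,2}e^{-ik_j\theta_j(s_j)}\,\frac{r_j(s_j)}{a_j}\,ds_j\ .
$$
The integrand vanishes when some $r_j(s_j)$ is small, so $f_k$ is smooth, also at radial orbits. Differentiating (\ref{P}) and using $|v_j|\ls r_j^{-1/2}$, one finds
$$
|XP_j|\ls r_j^{-2}|w_j|+r_j^{-1/2}|F_j|\le\beta\ .
$$
Hence, by (\ref{Lagr}), at fixed $s$,
$$
|Xx_j(s)|+|Xr_j(s)|+|X\theta_j(s)|\ls\beta\ ,\qquad |Xv_j(s)|\ls\beta\,r_j(s)^{-3/2}\ .
$$
By (\ref{symb}), applying $X$ to the integrand multiplies its bound by $\beta$ times the sum of $|k|$, $1/\ell$ and $1/r$, evaluated at the point of integration. There $1/r\le1/\ell\ls1/u$. Therefore
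\begin{equation}\label{Xf}
|Xf_k|\ls\beta\,(u^{-1}+|k|)\,M_u\ .
\end{equation}
Only the first derivatives of $f$ have been used so far.

\nl
Next, applying $K_j$ multiplies the bounds (\ref{symb}) by $C(r_j^{-1/2}\ell^{-1}+r_j^{-3/2})\ls1/u$, with the loss of one derivative. So $u^4K_j^4f$ has the same support as $f$ and satisfies (\ref{symb}) up to order one, with $M\ls1$. If $k\neq0$, choose $j$ with $|k_j|\ge|k|/2$. By (\ref{eig}),
$$
f_k=a_j^{6}\,(uk_j)^{-4}\,(u^4K_j^4f)_k\ .
$$
Apply $|f_k|\ls M_u$ and (\ref{Xf}) to $u^4K_j^4f$, and use $|Xa_j|\ls\beta$. Both bounds gain a factor $(u|k|)^{-4}$, which proves the lemma. \fine

\subsubsection{Conclusion of the proof of Theorem \ref{thm.av}}

Let $\|g\|=1$ and $\g:=\e^{1/3}$. Write
$$
g=g^{\rm sing}+g^{\rm reg}\ ,\qquad g^{\rm sing}:=g\,\zeta(\tau/\g)\ ,\qquad g^{\rm reg}=\sum_ug^u\ ,\qquad g^u:=g\,\big(\zeta(\tau/u)-\zeta(2\tau/u)\big)\ ,
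$$
where $u$ runs over $2\g,4\g,8\g,\dots$ Since $\tau$ is bounded on $\D'$, there are $O(|\log\e|)$ non--zero terms. Each $g^u$ satisfies the hypotheses of Lemma~\ref{lem.Four}. By Lemma~\ref{lem.mean},
\begin{equation}\label{sing}
\int_{\D'}\big|g^{\rm sing}-\av{g^{\rm sing}}\big|\,d\xi\ls\g\,|\log\e|\ .
\end{equation}
For the regular part define, with sums over all $u$ and all $k\neq0$,
$$
\chi_{u,k}:=\frac{g^u_k}{\g-ik\cdot\o}\ ,\qquad\chi:=\sum\chi_{u,k}\ ,\qquad\chi^*:=\sum|\chi_{u,k}|\ ,\qquad Y:=\sum|X\chi_{u,k}|\ .
$$
By Lemma~\ref{lem.Four} these series, and the one for $K\chi$, converge uniformly on $\overline\U$. By (\ref{eig}), $K\chi=\g\chi-(g^{\rm reg}-\av{g^{\rm reg}})$. Hence, along a solution,
$$
g^{\rm reg}-\av{g^{\rm reg}}=\g\chi+\e X\chi-\frac{d\chi}{dt}\ .
$$
The flow of $K$ only changes the argument of $\chi_{u,k}$. So $|\chi_{u,k}|$ varies at speed at most $\e|X\chi_{u,k}|$, and $\chi^*(\xi(t))\le\chi^*(\xi)+\e\int_0^tY\,dt'$. It follows that
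\begin{equation}\label{path}
\sup_{0\le t\le T'}\Big|\int_0^t\big(g^{\rm reg}-\av{g^{\rm reg}}\big)dt'\Big|\le2\chi^*(\xi)+\int_0^{T'}(\g\chi^*+2\e Y)\,dt\ .
\end{equation}

\nl
It remains to integrate $\chi^*$ and $Y$. The divisors depend only on $a_1,a_2$, and Lemma~\ref{lem.mean} is uniform in $a_1,a_2$. Integrating first in the variable $\o_j$ which has the larger $|k_j|$, we get
\begin{equation}\label{div}
\iint\frac{da_1da_2}{|\g-ik\cdot\o|}\ls\frac{\log(2|k|/\g)}{|k|}\ ,\qquad\quad\iint\frac{|k|\,da_1da_2}{|\g-ik\cdot\o|^2}\ls\frac1\g\ .
\end{equation}
Also, for $\g\le u\ls1$,
\begin{equation}\label{sums}
\sum_{k\ne0}\frac{\log(2|k|/\g)}{|k|\,(1+u|k|)^{3}}\ls\frac{|\log\e|}u\ ,\qquad\quad\sum_{k\neq0}\frac1{(1+u|k|)^{4}}\ls\frac1{u^2}\ .
\end{equation}
Lemma~\ref{lem.Four}, the first estimate in (\ref{mean}), (\ref{div}) and (\ref{sums}) give
\begin{equation}\label{chi}
\int_{\D'}\chi^*\,d\xi\ls\sum_uu\,l(u)\,\frac{|\log\e|}u\ls|\log\e|^3\ .
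\end{equation}
As for $Y$, since $|X\o_j|\ls\beta$,
$$
|X\chi_{u,k}|\ls\beta\,\av{W_u}\Big(\frac{u^{-1}(1+u|k|)^{-3}}{|\g-ik\cdot\o|}+\frac{|k|\,(1+u|k|)^{-4}}{|\g-ik\cdot\o|^2}\Big)\ .
$$
The other planets enter only through $\beta$. By (\ref{third}), the integral of $\beta$ over their states is $\ls r_1^{-2}r_2^{-1/2}+r_2^{-2}r_1^{-1/2}+W$. This is $\ls B_\e$, because $\Delta>\e$ on $\U$. By the second estimate in (\ref{mean}), (\ref{div}) and (\ref{sums}),
\begin{equation}\label{Y}
\int_\U Y\,d\xi\ls\sum_uu\,|\log\e|^3\Big(\frac{|\log\e|}{u^2}+\frac1{\g u^2}\Big)\ls\frac{|\log\e|^3}{\g^2}\ .
\end{equation}
Combining (\ref{Liouville}), (\ref{sing}), (\ref{path}), (\ref{chi}) and (\ref{Y}), we see that the quantity to be estimated is
$$
\ls\ \e\,|\log\e|^3+\e T\Big(\g+\frac\e{\g^2}\Big)|\log\e|^3\ \ls\ (1+\e T)\,\eta_\e\ .
$$
Theorem~\ref{thm.av} is proved. \fine

\section{Proof of Theorem~\ref{thm.LL}}\label{sec.LL}

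By reversibility it is enough to consider $t\ge0$. We first show that few solutions leave $\U$ by coming close to a collision.

\begin{lem}\label{lem.exit}
The initial data in $\D$ for which, at some time $t\in[0,T']$, some pair of planets has $\Delta\le\e$ or $r_1r_2\le\e^{4/3}$, form a set of measure $\ls(1+T)\,\e^{4/3}$.
\end{lem}

\nl
{\bf Proof of Lemma~\ref{lem.exit}.} Fix the pair, and let $Z_1:=\{\Delta\le2\e\}$ and $Z_2:=\{r_1r_2\le2\e^{4/3}\}$. By (\ref{third}), $\Delta^{-2}$ and $(r_1r_2)^{-1}$ are integrable on $\D$. So the data in $Z_1\cup Z_2$ have measure $\ls\e^{4/3}$. For the other data in question, either $\log\Delta$ decreases by $\log2$ while the solution is in $Z_1\cap\U$, or $\log(r_1r_2)$ does so while the solution is in $Z_2\cap\U$.

\nl
On $\U$ all the $r_i$ are $\gtrsim\e^{4/3}$. Hence $\e|w_j|\ls\e^{1/3}$ and $|\dot x_j|\ls r_j^{-1/2}$. Thus $\log\Delta$ has speed $\ls r^{-1/2}/\Delta\le2\e W$ on $Z_1$, where $\tau\ls\e$, and $\log(r_1r_2)$ has speed $\ls r_1^{-3/2}+r_2^{-3/2}$. By (\ref{Liouville}), Markov's inequality, Lemma~\ref{lem.mean} and (\ref{marg}), the measure of these data is
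$$
\ls T\e^2|\log\e|+T\iint_{Z_2,\ r_1,r_2\ls1}r_1^{-2}r_2^{-1/2}\,dx_1dx_2\ls T\e^{4/3}\ .
$$
This proves the lemma. \fine

\nl
We now estimate the variation of $E_1$; the other planets are treated in the same way.

\begin{itemize}
\item[(i)] The derivative $\dot E_1=\e XE_1$ is a sum over the planets $i\neq1$. The term $i=2$ is $\e m_2$ times
$$
c_1\,v_1\cdot\frac{x_2-x_1}{\Delta^3}+\frac1{c_2}\,\frac{v_2\cdot x_1}{r_1^3}\ .
$$
The second summand, due to the recoil of the Sun, is not admissible: it is too singular at $r_1=0$.

\item[(ii)] To remedy this, we assign the recoil energy mainly to the planet which is closer to the Sun. Put
$$
\rho^2:=r_1^2+r_2^2\ ,\qquad\lambda:=\frac{r_2^2}{\rho^2}\ ,\qquad\psi:=\frac{\lambda\,v_1\cdot v_2}{c_1c_2}\ .
$$
Adding $K\psi$ to the expression in (i), we obtain
\begin{equation}\label{g}
g:=c_1\,v_1\cdot\frac{x_2-x_1}{\Delta^3}+\frac{v_2\cdot x_1}{c_2\,r_1\rho^2}-\frac{v_1\cdot x_2}{c_1\,r_2\rho^2}+\frac{(K\lambda)\,v_1\cdot v_2}{c_1c_2}\ .
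\end{equation}

\item[(iii)] The function $g$ is admissible, with $\|g\|\ls1$. Indeed, it is a polynomial in $(v_1,v_2)$, and each $x$--derivative multiplies the natural bound for each coefficient by $C/\ell$. It is therefore enough to check that every monomial is $\ls W$ when $|v_j|$ is replaced by $r_j^{-1/2}$. For the first three terms of (\ref{g}) this follows from $\Delta\ls\rho$. For the last one, $|\partial_{x_j}\lambda|\ls r_j/\rho^2$ gives the bound $\rho^{-3/2}(r_1r_2)^{-1/2}\ls r^{-1/2}\rho^{-2}\ls W$.

\item[(iv)] One has $g=c_1K_1(1/\Delta)-c_2^{-1}K_1(v_1\cdot v_2)+K\psi$. Hence $\av g=0$ whenever the two ellipses are non--radial and disjoint, that is, almost everywhere.

\item[(v)] On $\overline\U$ we have $\e|\psi|\ls\e(r_1r_2)^{-1/2}\le\e^{1/3}$. Moreover $|\partial_x\lambda|\ls1/\rho\le(r_1r_2)^{-1/2}$, so that
$$
|X\psi|\ls|F_1|\,r_2^{-1/2}+|F_2|\,r_1^{-1/2}+(r_1r_2)^{-1}\sum_ir_i^{-1/2}\ .
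$$
By (\ref{third}), $\int_{\D'}|X\psi|\,d\xi\ls1$.
\end{itemize}

\noindent
Let $\psi_i$ and $g_i$ be the functions $\psi$ and $g$ built on the pair $(1,i)$. Then
$$
\frac d{dt}\Big(E_1+\e\sum_{i\neq1}m_i\psi_i\Big)=\e\sum_{i\ne1}m_ig_i+\e^2\sum_{i\neq1}m_iX\psi_i\ .
$$
By (iii)--(v), Theorem~\ref{thm.av} and (\ref{Liouville}),
$$
\int_\D\ \sup_{0\le t\le T'}|E_1(t)-E_1(0)|\,d\xi\ls(1+\e T)\eta_\e+\e^{1/3}+\e^2T\ls(1+\e T)\,\eta_\e\ .
$$
On $\D'$ the map $E_j\mapsto a_j$ is Lipschitz. Put $\delta':=\min\{\delta,A_-/4\}\asymp\delta$. By Markov's inequality and Lemma~\ref{lem.exit}, outside a set of measure $\ls\delta^{-1}(1+\e T)\eta_\e$ the following holds on $[0,T']$: all the $a_j$ vary by at most $\delta'$, and every pair has $\Delta>\e$ and $r_1r_2>\e^{4/3}$. Then the solution is in $\U$ at time $T'$, which means that
\begin{equation}\label{stay}
T_*>T\ .
\end{equation}
This finishes the proof of Theorem~\ref{thm.LL}. \fine

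\section{Proof of Theorems~\ref{thm.G} and \ref{thm.enc}}

\subsection{Gauss's flow}

The elements of one planet range in the five--dimensional manifold
$$
\Orb:=\big\{(a,G,e):\ a>0\,,\ G\cdot e=0\,,\ |G|^2=a(1-|e|^2)\big\}\ ,
$$
which the map $(a,G,e)\mapsto(a,G/\sqrt a+e,G/\sqrt a-e)$ identifies with $\R_+\times S^2\times S^2$. Lebesgue measure projects to a smooth volume ``vol'' on $\Orb^n$. The Poisson bracket
$$
\{f,g\}:=\sum_jm_j^{-1}\big(\partial_{x_j}f\cdot\partial_{v_j}g-\partial_{v_j}f\cdot\partial_{x_j}g\big)
$$
descends to $\Orb^n$, and its Hamiltonian vector fields preserve vol and the $a_j$. The maps $\phi^\theta$ are symplectic and fix $z$. Hence, where the ellipses are non--radial and disjoint, (\ref{Gauss}) reads
$$
b=\{z,U\}\ ,\qquad U:=-\sum_{i<j}m_im_j\big\langle|x_i-x_j|^{-1}\big\rangle\ .
$$
We work in the compact part $\Orb^n_A$ of $\Orb^n$ where $A_-\le a_j\le A_+$ for all $j$.

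\nl
A {\sl crossing} is a pair $i<j$ together with a common point of the ellipses $i$ and $j$. Let $N\subset\Orb^n$ be the closed set where some $G_j$ vanishes, or two ellipses are tangent at a common point, or there are at least two crossings. Let $\Sigma$ be the set of points outside $N$ with exactly one crossing.

\begin{lem}\label{lem.N}
The $u$--neighborhood $N_u$ of $N$ in $\Orb^n_A$ has volume $O(u^2)$, and $b\in L^2(\Orb^n_A)$.
\end{lem}

\nl
{\bf Proof of Lemma~\ref{lem.N}.} A non--radial ellipse is the set $\{y:\ G\cdot y=0\,,\ |y|+e\cdot y=|G|^2\}$, so $N$ is semi--algebraic. It has codimension at least two, as a count of parameters shows.
\begin{itemize}
\item Radial ellipses depend on $3$ parameters out of $5$.
\item Tangent pairs depend on $7$ parameters out of $10$: a point, a direction and two speeds.
\item A pair with two common points is either coplanar ($2+3+3=8$ parameters), or the two points lie on opposite rays from the Sun. In the second case the points give $4$ parameters, and each ellipse through them gives $2$ more.
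\item The ellipses meeting a given one depend on $4$ parameters. So crossings in two different pairs also have codimension two.
\end{itemize}
A bounded semi--algebraic set of dimension $d$ can be covered by $O(u^{-d})$ balls of radius $u$ \cite[Ch.~5]{YC}. This proves the first claim.

\nl
Since $|\partial_{v_j}z_j|\ls r_j^{-1/2}$, $|b|$ is bounded by a constant times the sum of $\av W$ over the pairs. Split $W$ into the pieces $W\ind{u/2<\tau\le u}$, with $u\ls1$ dyadic. If $\tau>u/2$, then $\Delta\gtrsim u$ and so $W\ls B_u$. By Lemma~\ref{lem.mean},
$$
\int\av W^2d\nu\le2\sum_u\int\av{W_u}\,\av{W\ind{\tau>u/2}}\,d\nu\ls\sum_uu\,l(u)^3<\infty\ .
$$
This proves the second claim. \fine

\nl
The local structure described in the next lemma was found in \cite{GM,GT} for the restricted problem. We give a short proof.

\begin{lem}\label{lem.loc}
Near a point of $\Sigma$, the distance between the two crossing ellipses equals $|D|$, where $D$ is a smooth function with $dD\ne0$. Moreover $U=U_0+U_1|D|$, with $U_0,U_1$ smooth and $U_1>0$.
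\end{lem}

\nl
{\bf Proof of Lemma~\ref{lem.loc}.} Label the two ellipses $1$ and $2$. Their tangents at the crossing are independent. So, as the two mean anomalies vary near the crossing, $x_1-x_2$ describes an embedded surface, which depends smoothly on $z$. Let $D(z)$ be the signed distance of the origin from this surface. Displacing $x_1$ from the crossing point along the normal, at fixed $v_1$, shows that $dD\neq0$. The function $\Delta^2$ has a non--degenerate minimum $D^2$. By Morse's lemma with parameters,
\begin{equation}\label{Morse}
\Delta^2=D^2+|y|^2
\end{equation}
in suitable local coordinates $y\in\R^2$ on the torus of the mean anomalies. Hence, up to a smooth function, $\av{1/\Delta}$ equals $\int p(y,z)(D^2+|y|^2)^{-1/2}dy$, where $p$ is smooth, has compact support in $y$ and is positive at $y=0$. The mean of $p$ over a circle centered at $y=0$ is a smooth even function of the radius. By \cite{W} it can be written as $\tilde p(|y|^2,z)$, with $\tilde p$ smooth on the whole line in its first argument. The integral is therefore
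$$
2\pi\int_{|D|}^\infty\tilde p(s^2-D^2,z)\,ds=2\pi\int_0^\infty\tilde p(s^2-D^2,z)\,ds-2\pi|D|\int_0^1\tilde p\big(D^2(s^2-1),z\big)\,ds\ .
$$
The other pairs contribute smooth terms to $U$, and the lemma follows. \fine

\nl
Thus $\Sigma=\{D=0\}$ locally. On its two sides $b$ coincides with the smooth, volume preserving fields $b^\pm:=\{z,U_0\pm U_1D\}$. Since $\{D,D\}=0$, the derivative of $D$ along $b$,
$$
\kappa:=\{D,U_0\}+|D|\,\{D,U_1\}\ ,
$$
is Lipschitz across $\Sigma$.

\begin{defin}\label{def.reg}
A point of $\Sigma$ is {\bf transversal} if $\kappa\ne0$ there. Let $\Omega$ be the open set obtained by removing from $\Orb^n$ the set $N$ and the non--transversal points of $\Sigma$. A {\bf regular solution} of {\rm(\ref{Gauss})} is a continuous curve in $\Omega$ which meets $\Sigma$ at isolated times and solves {\rm(\ref{Gauss})} at all other times.
\end{defin}

\nl
{\bf Proof of Theorem~\ref{thm.G}, (i).} At a transversal point $b^+$ and $b^-$ cross $\Sigma$ in the same direction and with the same flux. Hence through each point of $\Omega$ there passes a unique maximal regular solution, and these solutions form a continuous local flow $\Phi^\s$ which preserves vol. In particular, the analogue of (\ref{Liouville}) holds for $\Phi^\s$ on $\Orb^n_A$.

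\nl
To prove completeness we use a flux argument in the spirit of \cite{Ai}. Fix $S>0$; negative times are treated in the same way. Since $b\in L^1$, almost every solution has finite length up to time $S$. If such a solution stops before time $S$, it converges either to a point of $N$ or to a non--transversal point of $\Sigma$.

\nl
A solution which starts outside $N_u$ and reaches $N$ has length at least $u$ inside $N_u$. By Lemma~\ref{lem.N}, the volume of these initial points is at most
$$
\frac Su\int_{N_u}|b|\le\frac Su\,({\rm vol}\,N_u)^{1/2}\,\|b\|_{L^2(N_u)}\longrightarrow0\qquad(u\to0)\ .
$$
So almost no solution reaches $N$. Next, cover $\Sigma$ by countably many neighborhoods as in Lemma~\ref{lem.loc}, on each of which $b$ is bounded. Suppose a solution converges to a non--transversal point in one of them. During its last time interval of length $u$ it has $|\kappa|=O(u)$, and hence $|D|=O(u^2)$. For all small $u$ it therefore spends a time $u$ in a set of volume $O(u^2)$. Such initial points have volume $O(u)$ for every small $u$, hence volume zero. This proves completeness.

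\nl
To show that $\s_*<\infty$ on a set of positive measure, it is enough, by the flow--box theorem, to find one transversal point in the interior of $\Orb^n_A$. Take $A_-<a_1\le a_2<A_+$. Let the ellipses $1$ and $2$ be horizontal and prograde. Let the first be a circle, and choose the second so that $a_2(1-|e_2|)<a_1$ and $a_2(1-|e_2|^2)\ne a_1$. They cross transversally at two points $y,y'$ with $y\times y'\ne0$. Choose the other ellipses so that there is no further crossing.

\nl
The proof of Lemma~\ref{lem.loc} applies to each of the two crossings. Near this configuration it gives $U=U_0+U_1|D|+U_1'|D'|$, with $U_1,U_1'>0$. Let $h_j(y):=-G_j\cdot y/G_{j,3}$ be the height of the $j^{\rm th}$ orbital plane above $y$. To first order, $D=h_1(y)-h_2(y)$ and $D'=h_1(y')-h_2(y')$. Since $\{G_{j,1},G_{j,2}\}=G_{j,3}/m_j$, at the chosen configuration we have
$$
\{D,D'\}=(y\times y')_3\Big(\frac1{m_1G_{1,3}}+\frac1{m_2G_{2,3}}\Big)\ne0\ .
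$$
So $dD$ and $dD'$ are independent, and on $\{D=0\}$ the function $\kappa$ has the non--zero jump $2U_1'\{D,D'\}$ across $\{D'=0\}$. Therefore $\kappa\ne0$ at some nearby point with $D=0\neq D'$. This point is transversal. \fine

\subsection{Comparison with the true motion}

{\bf Proof of Theorem~\ref{thm.G}, (ii).} By (i) we may choose a compact set $Z\subset\Omega\setminus\Sigma$ of points whose regular solutions are defined on $[0,S]$, such that the data in $\D$ with $z\notin Z$ have measure at most $\vartheta/2$. Let $V\subset\Omega$ be a compact neighborhood of $\bigcup_{0\le\s\le S}\Phi^\s(Z)$. On $V$ the field $b$ is bounded and all perihelion distances exceed some $r_0>0$. On $V\cap\Sigma$ we have $|\kappa|\ge\kappa_0>0$, so the number of crossings on $[0,S]$ is uniformly bounded for $z\in Z$. From now on, constants may depend on $S$, $\vartheta$, $Z$ and $V$.

\nl
Along the true motion,
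$$
\dot z_j=\e\sum_{i\neq j}m_ig_{ji}\ ,\qquad g_{ji}:=\partial_{x_j}z_j\cdot\frac{v_i}{c_i}+c_j\,\partial_{v_j}z_j\cdot\frac{x_i-x_j}{|x_i-x_j|^3}\ .
$$
Multiply $g_{ji}$ by $(1-\zeta(r_i/r_0))(1-\zeta(r_j/r_0))$. Its components become admissible, while $g_{ji}$ and $\av{g_{ji}}$ are unchanged for $z\in V$. Since $\av{v_i}=0$, we have $\sum_im_i\av{g_{ji}}=c_jb_j=b_j+O(\e)$ on $V\setminus\Sigma$. By (\ref{Liouville}), almost every true solution spends zero time over $\Sigma$ before time $T_*$.

\nl
Now apply Theorem~\ref{thm.av}, Markov's inequality and (\ref{stay}) with $T=S/\e$. Outside a further set of measure $\vartheta/2$ we have $T_*>S/\e$, and the curve $y(\s):=z(\s/\e)$ satisfies
\begin{equation}\label{pseudo}
y(\s)=\hat y(\s)+O(\eta_\e)\ ,\qquad\hat y(\s):=y(0)+\int_0^\s b(y(\s'))\,d\s'\ ,
\end{equation}
for $\s\le S$, as long as $y$ stays in $V$. We compare $y$ with $y^0(\s):=\Phi^\s(y(0))$. While $y^0$ is away from $\Sigma$, (\ref{pseudo}) and Gronwall's inequality propagate the bound $y-y^0=O(\eta_\e)$.

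\nl
Consider then a small fixed neighborhood of a point where $y^0$ crosses $\Sigma$, in which, say, $\kappa\ge\kappa_0/2$. Extend $D$ smoothly to the ambient space $\R^{7n}$. Then
$$
\frac d{d\s}D(y^0)=\kappa(y^0)\ ,\qquad\frac d{d\s}D(\hat y)=\nabla D(\hat y)\cdot b(y)=\kappa(y)+O(\eta_\e)\ ,\qquad D(y)=D(\hat y)+O(\eta_\e)\ .
$$
Let $\s_1$ be the first time at which $D(y)$ or $D(y^0)$ vanishes. Until then both curves are governed by the smooth field $b^-$, so $y-y^0=O(\eta_\e)$ up to time $\s_1$. At that time $D(y^0)$ and $D(\hat y)$ are $O(\eta_\e)$, and both increase with speed at least $\kappa_0/4$. Hence $D(y)$ and $D(y^0)$ are positive from a time $\s_1+O(\eta_\e)$ on. Since $b$ is bounded, $y-y^0$ is still $O(\eta_\e)$ at that time. Afterwards both curves are governed by $b^+$, and Gronwall's inequality applies again.

\nl
Repeating this a bounded number of times, we get $y-y^0=O(\eta_\e)$ as long as $\s\le S$ and $y\in V$. For small $\e$ this bound prevents $y$ from leaving $V$, so it holds on all of $[0,S]$. \fine

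\subsection{Close encounters}

{\bf Proof of Theorem~\ref{thm.enc}.} Fix $S,\vartheta,\delta>0$, and apply the preceding proof on the interval $[0,S+1]$. We discard a set of measure $\vartheta$ and keep the notation $Z$, $V$.

\nl
For $0\le\s\le\min\{\s_*,S\}-\delta$ the ellipses of $\Phi^\s(z)$ are at a positive distance from each other, depending on $z$ but not on $\e$. Each planet lies on its osculating ellipse, and $R\to0$. By Theorem~\ref{thm.G}, the remaining data with $\e T_R<\min\{\s_*,S\}-\delta$ have measure tending to $0$.

\nl
Conversely, suppose that $\s_*\le S$, and label $1$ and $2$ the pair which crosses at time $\s_*$. Consider
$$
g:=R^{-2}\,\zeta(\Delta/R)\ .
$$
On its support $1/R\le1/\Delta\le1/\ell$, so $g$ is admissible and $\|g\|\ls1$ uniformly in $R$. Below, $c,c',c''$ are positive constants depending on $V$. By (\ref{Morse}), $\av g\ge c$ at the points of $V$ where the two ellipses are at distance $|D|\le R/4$. Since $b$ is bounded on $V$ and $\eta_\e=o(R)$, Theorem~\ref{thm.G} shows that this is the case for $z(t)$ when $|\e t-\s_*|\le c'R$. Therefore, with $t_1:=(\s_*+c'R)/\e$,
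$$
\e\int_0^{t_1}\av g\,dt\ge c''R\ .
$$
By Theorem~\ref{thm.av} and Markov's inequality, applied to all pairs, outside a set of measure $O(\eta_\e/R)$ we have $|\e\int_0^{t_1}(g-\av g)\,dt|<c''R$. Then $g$ does not vanish identically along the solution on $[0,t_1]$, that is, $\e T_R\le\s_*+c'R$. Since $\vartheta$ and $\delta$ are arbitrary, the convergence in measure follows.

\nl
In particular $\meas\{T_R=\infty\,,\ \s_*\le S-1\}\to0$ for every $S$. Letting $S\to\infty$ gives the first inequality in (\ref{upper}). The second one is Theorem~\ref{thm.G}, (i). \fine

\begin{thebibliography}{99}
\footnotesize

\bibitem{Ai} M. Aizenman, {\sl A sufficient condition for the avoidance of sets by measure preserving flows in $\R^n$}, Duke Math. J. {\bf 45} (1978), 809--813.

\bibitem{An} D.V. Anosov, {\sl Averaging in systems of ordinary differential equations with rapidly oscillating solutions}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 24} (1960), 721--742.

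\bibitem{A} V.I. Arnold, {\sl Small denominators and problems of stability of motion in classical and celestial mechanics}, Russian Math. Surveys {\bf 18}:6 (1963), 85--191.

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, {\sl Mathematical aspects of classical and celestial mechanics}, third edition, Springer, 2006.

\bibitem{B} R.H. Battin, {\sl An introduction to the mathematics and methods of astrodynamics}, revised edition, AIAA, 1999.

\bibitem{BM} S.V. Bolotin, R.S. MacKay, {\sl Periodic and chaotic trajectories of the second species for the $n$--centre problem}, Celestial Mech. Dynam. Astronom. {\bf 77} (2000), 49--75.

\bibitem{CPi} L. Chierchia, G. Pinzari, {\sl The planetary $N$--body problem: symplectic foliation, reductions and invariant tori}, Invent. Math. {\bf 186} (2011), 1--77.

\bibitem{CPu} L. Chierchia, F. Pusateri, {\sl Analytic Lagrangian tori for the planetary many--body problem}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 849--873; arXiv:1206.3475.

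\bibitem{CFG} A. Clarke, J. F\'ejoz, M. Guardia, {\sl A counterexample to the theorem of Laplace--Lagrange on the stability of semimajor axes}, arXiv:2303.05979.

\bibitem{F} J. F\'ejoz, {\sl D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman)}, Ergodic Theory Dynam. Systems {\bf 24} (2004), 1521--1582.

\bibitem{GM} G.F. Gronchi, A. Milani, {\sl Averaging on Earth--crossing orbits}, Celestial Mech. Dynam. Astronom. {\bf 71} (1998), 109--136.

\bibitem{GT} G.F. Gronchi, C. Tardioli, {\sl The evolution of the orbit distance in the double averaged restricted 3--body problem with crossing singularities}, Discrete Contin. Dyn. Syst. Ser. B {\bf 18} (2013), 1323--1344.

\bibitem{GKZ} M. Guardia, V. Kaloshin, J. Zhang, {\sl Asymptotic density of collision orbits in the restricted circular planar 3 body problem}, Arch. Ration. Mech. Anal. {\bf 233} (2019), 799--836.

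\bibitem{K} T. Kasuga, {\sl On the adiabatic theorem for the Hamiltonian system of differential equations in the classical mechanics, I--III}, Proc. Japan Acad. {\bf 37} (1961), 366--382.

\bibitem{LP} J. Laskar, A.C. Petit, {\sl AMD--stability and the classification of planetary systems}, Astron. Astrophys. {\bf 605} (2017), A72.

\bibitem{Nei} A.I. Neishtadt, {\sl Averaging in multifrequency systems, II}, Soviet Phys. Dokl. {\bf 21} (1976), 80--82.

\bibitem{Nek} N.N. Nekhoroshev, {\sl An exponential estimate of the time of stability of nearly--integrable Hamiltonian systems}, Russian Math. Surveys {\bf 32}:6 (1977), 1--65.

\bibitem{Nie} L. Niederman, {\sl Stability over exponentially long times in the planetary problem}, Nonlinearity {\bf 9} (1996), 1703--1751.

\bibitem{O} E.J. \"Opik, {\sl Collision probabilities with the planets and the distribution of interplanetary matter}, Proc. Roy. Irish Acad. Sect. A {\bf 54} (1951), 165--199.

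\bibitem{P} G. Pinzari, {\sl Perihelia reduction and global Kolmogorov tori in the planetary problem}, Mem. Amer. Math. Soc. {\bf 255} (2018).

\bibitem{W} H. Whitney, {\sl Differentiable even functions}, Duke Math. J. {\bf 10} (1943), 159--160.

\bibitem{YC} Y. Yomdin, G. Comte, {\sl Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf 1834}, Springer, 2004.

\bibitem{arb} {\sl The $N$--body problem with arbitrary masses: invariant tori via a nested critical point framework}, preprint, arXiv:2612.45189.

\end{thebibliography}

\end{document}
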